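\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mcA}{\mathcal A}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Cu}{Cu}

\title{Invariant measures and Rokhlin towers for minimal actions on compact spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Kakutani--Rokhlin lemma, with open levels and an error that is uniform over all invariant measures, for minimal actions of arbitrary groups on arbitrary infinite compact metrizable spaces. We also show that an open set can be divided among finitely many continuous affine functions on the simplex of invariant measures. This extends Melleray's approximate divisibility theorem beyond Cantor spaces, and we determine exactly which actions have these properties. As an application, every strictly positive lower semicontinuous affine function on the trace simplex of the crossed product of a free minimal action of a countably infinite group is the rank function of a positive element.
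\end{abstract}
\maketitle

\section{Introduction}

This paper is about the set $K_G$ of Borel probability measures preserved by a group $G$ of homeomorphisms of a compact metrizable space $X$. When $X$ is a Cantor space and $G$ is generated by one minimal homeomorphism, $K_G$ is called a \emph{dynamical simplex}, and it determines the system up to orbit equivalence \cite{GPS}. Ibarluc\'ia and Melleray \cite{IM} characterized dynamical simplices. The two substantial conditions in their characterization both say that clopen sets can be cut in a prescribed way for all measures at once. One goes back to Glasner and Weiss \cite{GW}. The other, approximate divisibility, turned out to hold for every minimal action on a Cantor space.

\begin{theorem*}[Melleray \cite{Mel}]
Suppose that $G$ acts minimally on a Cantor space. Given a clopen set $A$, an integer $n\ge 1$ and $\varepsilon>0$, some clopen $B\subseteq A$ satisfies $\mu(A)-\varepsilon\le n\mu(B)\le\mu(A)$ for all $\mu\in K_G$.
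\end{theorem*}

The proof builds a clopen partition into tall columns by repeated cutting and stacking. On a connected space every cut leaves a boundary, and there is no bound on the number of cuts. This is harmless if $X$ has a basis of open sets whose boundaries are null for all invariant measures. However, already minimal homeomorphisms may have no such basis \cite{LW}. Our first result is that the columns exist anyway.

\begin{theorem*}
Suppose that $G$ acts minimally on an infinite compact metrizable space $X$. For every $n\ge1$ and $\varepsilon>0$ there are open sets $V_1,\dots,V_s$ and elements $g_{t,j}\in G$ \textup{(}$1\le t\le s$, $1\le j\le n$\textup{)} such that the sets $g_{t,j}V_t$ are pairwise disjoint and their union has measure greater than $1-\varepsilon$ for every $\mu\in K_G$.
\end{theorem*}

The group need not be amenable, the action need not be free, and the space may be infinite-dimensional. For $G=\Z$ the statement follows from the tower construction of Lindenstrauss \cite{Lin}. For free actions of amenable groups it follows from Niu's uniform Rokhlin property \cite{Niu}, in the cases where that property is known; see \cite{Niu,KS,Nar}. The uniform Rokhlin property asks in addition that the columns have F\o lner shapes, and we make no claim about shapes.

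The second result contains approximate divisibility, as well as the Glasner--Weiss condition up to an arbitrarily small error. It is a fair division theorem in the spirit of Dubins and Spanier \cite{DS}, for a whole simplex of measures.

\begin{theorem*}
Suppose that $G$ acts minimally on an infinite compact metrizable space $X$. Let $A\subseteq X$ be open, and let $h_1,\dots,h_n$ be nonnegative continuous affine functions on $K_G$ with $\sum_k h_k(\mu)<\mu(A)$ for all $\mu\in K_G$. Then there are pairwise disjoint open sets $B_1,\dots,B_n\subseteq A$ with $\mu(B_k)>h_k(\mu)$ for all $k$ and all $\mu\in K_G$.
\end{theorem*}

For an arbitrary action, each of these two conclusions is equivalent to the existence of open sets of uniformly small measure that meet every orbit (Theorem~\ref{t:equivalence}). Freeness is not enough, in contrast with the zero-dimensional case.

Exact values can be reached if open sets are replaced by positive operators. A well-known problem asks whether, in a simple unital infinite-dimensional C$^*$-algebra, every strictly positive lower semicontinuous affine function on the traces is the rank function of a positive element of the stabilization; see \cite{DT,Thi}. The answer is positive for $\mathcal Z$-stable algebras \cite{ERS} and for separable algebras of stable rank one \cite{Thi}. For crossed products we need no regularity assumption.

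\begin{theorem*}
Let a countably infinite group $G$ act freely and minimally on a compact metrizable space $X$, and set $\mcA=C(X)\rtimes_r G$. For every lower semicontinuous affine function $h$ from the tracial states of $\mcA$ to $(0,\infty]$, there is a positive $a\in\mcA\otimes\mathcal K$ such that $\lim_k\tau(a^{1/k})=h(\tau)$ for every tracial state $\tau$.
\end{theorem*}

Dynamical comparison is not used anywhere. Glasner and Liu \cite{GL} recently established it for minimal Cantor actions of amenable groups, and deduced that $K_G$ is then a dynamical simplex, but it fails for general groups \cite{BP}. We should also say that our results do not decide the main open question of the subject, namely whether every free minimal Cantor action of an amenable group is orbit equivalent to an action of $\Z$.

Section~\ref{s:partition} contains the construction on which everything rests: a partition of unity whose members are almost indicator functions, with a total error that does not depend on their number. We use it to build towers in Section~\ref{s:towers}, to divide open sets in Section~\ref{s:division}, and to realize ranks in Section~\ref{s:ranks}.

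\section{Partitions of unity with few fractional values}\label{s:partition}

Throughout, $G$ is a group of homeomorphisms of a compact metrizable space $X$. We assume that $K_G$ is nonempty, since otherwise the theorems above say nothing. We give $K_G$ the weak$^*$ topology and write $\Aff(K_G)$ for the space of continuous affine real functions on it.

\begin{defn}
A \emph{section} is an open subset of $X$ that meets every orbit. The action \emph{has small sections} if for every $\delta>0$ there is a section $U$ with $\mu(U)\le\delta$ for all $\mu\in K_G$.
\end{defn}

\begin{lemma}\label{l:minimal}
A minimal action on an infinite space has small sections.
\end{lemma}

\begin{proof}
Orbits are dense, hence infinite. So for each $N$, some nonempty open set $U$ has $N$ pairwise disjoint translates. Then $\mu(U)\le 1/N$ for all $\mu\in K_G$, and $U$ is a section by minimality.
\end{proof}

Given a section $U$, finitely many sets $g_i^{-1}U$ cover $X$. On a Cantor space one would take $U$ clopen and send each point $x$ to the first $g_ix$ that lies in $U$. In general we test membership of $U$ with a continuous function, and we use a \emph{different threshold for each $i$}. A point of $U$ is then close to at most one threshold, however many translates are needed.

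\begin{lemma}\label{l:key}
Let $U$ be a section. There are $g_1,\dots,g_r\in G$ and continuous functions $\varphi_1,\dots,\varphi_r\colon X\to[0,1]$ with sum $1$ such that:
\begin{enumerate}
\item the closed support of $\varphi_i$ is contained in $g_i^{-1}U$ for each $i$;
\item $\sum_{i=1}^r\mu(\{0<\varphi_i<1\})\le 2\mu(U)$ for every $\mu\in K_G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g_1,\dots,g_r$ such that the sets $g_i^{-1}U$ cover $X$, and then closed sets $C_i\subseteq g_i^{-1}U$ which still cover $X$. Let $m\colon X\to[0,1]$ be continuous, equal to $1$ on $\bigcup_i g_iC_i$ and to $0$ outside $U$. Pick pairwise disjoint nondegenerate closed intervals $I_1,\dots,I_r\subset(1/2,1)$. Let $\chi_i\colon[0,1]\to[0,1]$ be continuous, equal to $0$ to the left of $I_i$ and to $1$ to its right. Define
\[
u_i(x)=\chi_i(m(g_ix)),\qquad \varphi_i=u_i\prod_{j<i}(1-u_j).
\]
At every point some $u_i$ equals $1$, so $\sum_i\varphi_i=1-\prod_i(1-u_i)=1$. The support of $\varphi_i$ lies in $g_i^{-1}\{m\ge1/2\}$, which gives (1).

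Let $q(x)$ be the number of indices $i$ with $0<u_i(x)<1$. If $q(x)=0$, then all the $\varphi_i(x)$ are $0$ or $1$. In any case, $\varphi_i(x)>0$ forces either $0<u_i(x)<1$, or $i$ to be the least index with $u_i(x)=1$. Hence at most $2q(x)$ of the numbers $\varphi_i(x)$ lie strictly between $0$ and $1$. For $\mu\in K_G$, invariance and disjointness of the intervals give
\[
\int q\,d\mu\le\sum_{i=1}^r\mu\bigl(g_i^{-1}m^{-1}(I_i)\bigr)=\sum_{i=1}^r\mu\bigl(m^{-1}(I_i)\bigr)\le\mu(U).
\]
This proves (2).
\end{proof}

Whenever we apply Lemma~\ref{l:key}, we use the notation
\[
w_i(z)=\varphi_i(g_i^{-1}z),\qquad p(z)=\#\{i : 0<w_i(z)<1\},\qquad P_i=\{\varphi_i>1/2\}.
\]
One may think of $w_i(z)$ as the share of the point $g_i^{-1}z$ that is assigned to $z$. The functions $w_i$ and $p$ vanish outside $U$, and the open sets $P_i$ are pairwise disjoint. For $\mu\in K_G$ and $f\in C(X)$, invariance yields
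\begin{equation}\label{e:transport}
\int\sum_{i=1}^r w_i(z)f(g_i^{-1}z)\,d\mu(z)=\int f\,d\mu
\qquad\text{and}\qquad
\int p\,d\mu\le2\mu(U).
\end{equation}

\section{A uniform Kakutani--Rokhlin lemma}\label{s:towers}

\begin{defn}
A \emph{column of height $n$} is a sequence of open sets, its \emph{levels}, of the form $\gamma_1V,\dots,\gamma_nV$ with $\gamma_j\in G$. An \emph{$n$-castle} is a finite family of columns of height $n$ in which all levels, from all columns, are pairwise disjoint.
\end{defn}

This is the open counterpart of the dividing partitions of \cite{Mel}. To obtain a castle we list the points assigned to each $z\in U$ and cut the list into blocks. The list varies with $z$, and one new entry may displace all later cuts. We prevent these cuts from moving simultaneously by a second use of distinct thresholds.

\begin{theorem}\label{t:towers}
Assume that the action has small sections. For all $n\ge1$ and $\varepsilon>0$ there is an $n$-castle whose union has measure greater than $1-\varepsilon$ for every $\mu\in K_G$.
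\end{theorem}

\begin{proof}
Fix an integer $M>2n/\varepsilon$, and then a section $U$ such that
\[
(n+6M+8)\,\mu(U)\le\varepsilon/2\qquad\text{for all }\mu\in K_G.
\]
Apply Lemma~\ref{l:key} to $U$ and put $S_i=w_1+\dots+w_i$. Choose distinct numbers $\theta_0,\dots,\theta_r\in(0,1)$ and set $c_l=lM+\theta_l$. For $0\le l<r$ and $z\in X$, let
\[
J_l(z)=\{i : w_i(z)>1/2\text{ and }c_l<S_i(z)<c_{l+1}\}.
\]
For $J\subseteq\{1,\dots,r\}$, let $V_{l,J}$ be the interior of $\{z: J_l(z)=J\}$.

The open sets $g_i^{-1}V_{l,J}$, indexed by the triples $(l,J,i)$ with $i\in J$, are pairwise disjoint. Indeed, suppose that $x\in g_i^{-1}V_{l,J}$. Then $x\in P_i$, so $x$ determines $i$, and hence $z=g_ix$. The value $S_i(z)$ determines $l$, and finally $J=J_l(z)$. In each $J$ choose $\lfloor|J|/n\rfloor$ disjoint subsets of size $n$. For each $l$, each of these subsets indexes a column with levels $g_i^{-1}V_{l,J}$. We obtain an $n$-castle, and its union has measure $\int N\,d\mu$ for $\mu\in K_G$, where
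\[
N=\sum_{l,J}n\lfloor|J|/n\rfloor\,\mathbf 1_{V_{l,J}}.
\]

Fix $z\in U$. Call $l$ \emph{regular} if no $S_i(z)$ equals $c_l$ or $c_{l+1}$, and $w_i(z)\in\{0,1\}$ for every $i$ with $c_l<S_i(z)<c_{l+1}$. If $l$ is regular, then $J_l$ is constant near $z$ by continuity, so $z\in V_{l,J_l(z)}$.

At most $3p(z)$ values of $l$ are irregular. The second requirement fails for at most $p(z)$ of them. For the first, note that the fractional part of $S_i(z)$ starts from $S_0=0$ and changes only at indices with $0<w_i(z)<1$. It therefore takes at most $p(z)$ nonzero values. The $c_l$ have distinct nonzero fractional parts, so at most $p(z)$ of them occur among the $S_i(z)$. Each one that occurs affects at most two values of $l$.

At least $S_r(z)-p(z)$ indices $i$ satisfy $w_i(z)=1$. For these, the numbers $S_i(z)$ belong to $[1,r]\subset(c_0,c_r)$ and are at mutual distance at least $1$. Each interval $[c_l,c_{l+1}]$ thus contains at most $M+1$ of them. Consequently
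\[
\sum_{l\text{ regular}}|J_l(z)|\ge S_r(z)-p(z)-3(M+1)p(z).
\]
At most $S_r(z)/M+1$ of the sets $J_l(z)$ are nonempty, and rounding down to a multiple of $n$ costs less than $n$ for each. Hence
\[
N\ge\Bigl(1-\frac nM\Bigr)S_r-n\mathbf 1_U-(3M+4)\,p
\]
on $U$. This also holds outside $U$, where the right-hand side vanishes. Integrating and using \eqref{e:transport}, we get
\[
\int N\,d\mu\ge1-\frac nM-(n+6M+8)\,\mu(U)>1-\varepsilon.\qedhere
\]
\end{proof}

\section{Dividing open sets}\label{s:division}

We first divide an open set among continuous functions, and then convert those functions into sets. For an open set $A$, let $\mathcal F_n(A)$ be the convex set of $n$-tuples $(f_1,\dots,f_n)$ of nonnegative continuous functions on $X$ with $\sum_kf_k\le\mathbf 1_A$.

\begin{lemma}\label{l:lift}
Let $h_1,\dots,h_n\in\Aff(K_G)$ be nonnegative, with $\sum_kh_k(\mu)<\mu(A)$ for all $\mu\in K_G$. There is $(f_k)\in\mathcal F_n(A)$ such that $\int f_k\,d\mu>h_k(\mu)$ for all $k$ and all $\mu\in K_G$.
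\end{lemma}

\begin{proof}
Extend each $h_k$ homogeneously to the cone of finite positive invariant measures. The extension is continuous, additive and monotone. Let $\mathcal M$ be the compact convex set of $n$-tuples $\nu=(\nu_k)$ of such measures with $\sum_k\nu_k(X)=1$, and set
\[
\Phi(f,\nu)=\sum_k\Bigl(\int f_k\,d\nu_k-h_k(\nu_k)\Bigr)\qquad(f\in\mathcal F_n(A),\ \nu\in\mathcal M).
\]

Fix $\nu\in\mathcal M$ and let $\lambda$ be the supremum of the $\nu_k$ in the lattice of measures. It is nonzero and invariant. There is a Borel partition $(E_k)$ of $A$ with $\nu_k(E_k)=\lambda(E_k)$ for each $k$. Approximating the $E_k$ from inside by compact sets and applying Urysohn's lemma, we find
\[
\sup_{f\in\mathcal F_n(A)}\sum_k\int f_k\,d\nu_k\ge\lambda(A)>\sum_kh_k(\lambda)\ge\sum_kh_k(\nu_k).
\]
Thus $\sup_f\Phi(f,\nu)>0$ for every $\nu$.

The function $\Phi$ is affine in each variable and continuous in $\nu$. By the minimax theorem \cite{Fan}, $\sup_f\min_\nu\Phi=\min_\nu\sup_f\Phi>0$. So a single $f$ satisfies $\Phi(f,\nu)>0$ for all $\nu$. Apply this to tuples $\nu$ with only one nonzero entry.
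\end{proof}

\begin{prop}\label{p:round}
Let $U$ be a section and $(f_k)\in\mathcal F_n(A)$. There are pairwise disjoint open sets $B_1,\dots,B_n\subseteq A$ such that
\[
\mu(B_k)\ge\int f_k\,d\mu-4\mu(U)\qquad\text{for all $k$ and all }\mu\in K_G.
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:key} to $U$, write $f=\sum_kf_k$, and define
\[
a_i(z)=w_i(z)f(g_i^{-1}z),\qquad b_k(z)=\sum_iw_i(z)f_k(g_i^{-1}z).
\]
Let $R_i=a_1+\dots+a_i$ and $T_k=b_1+\dots+b_k$, with $R_0=T_0=0$. Then $R_r=T_n$, so for each $z$ we have two subdivisions of the same interval. Put
\[
W_{i,k}=\{z : w_i(z)>1/2,\ \ T_{k-1}(z)<R_{i-1}(z)<R_i(z)<T_k(z)\}
\]
and $B_k=\bigcup_i g_i^{-1}W_{i,k}$. These sets are open. We have $g_i^{-1}W_{i,k}\subseteq P_i\cap A$, because $a_i>0$ on $W_{i,k}$. For fixed $i$ the sets $W_{i,k}$ are pairwise disjoint. It follows that all the sets $g_i^{-1}W_{i,k}$ are pairwise disjoint, and hence so are the $B_k$.

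Fix $k$ and $z\in U$. The intervals $[R_{i-1}(z),R_i(z)]$ have length at most $1$. Those contained in the open interval $(T_{k-1}(z),T_k(z))$ therefore have total length at least $b_k(z)-2$, so at least $b_k(z)-2$ of them have positive length. All but at most $p(z)$ of the corresponding indices satisfy $w_i(z)=1$. Since $b_k$ vanishes outside $U$, we obtain
\[
\sum_i\mathbf 1_{W_{i,k}}\ge b_k-2\cdot\mathbf 1_U-p
\]
on all of $X$. The left-hand side integrates to $\mu(B_k)$, and \eqref{e:transport} concludes the proof.
\end{proof}

Together with Lemma~\ref{l:minimal}, the next result contains the first two of our theorems from the introduction.

\begin{theorem}\label{t:equivalence}
The following conditions on the action are equivalent.
\begin{enumerate}
\item It has small sections.
\item For all $n\ge1$ and $\varepsilon>0$, there is an $n$-castle whose union has measure greater than $1-\varepsilon$ for every $\mu\in K_G$.
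\item If $A$ is open and $h_1,\dots,h_n\in\Aff(K_G)$ are nonnegative with $\sum_kh_k(\mu)<\mu(A)$ on $K_G$, then there are pairwise disjoint open sets $B_k\subseteq A$ with $\mu(B_k)>h_k(\mu)$ on $K_G$.
\item For every $n\ge1$ there are $n$ pairwise disjoint open sets, each of measure greater than $1/(n+1)$ for every $\mu\in K_G$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (1)$\Rightarrow$(2) is Theorem~\ref{t:towers}. For (1)$\Rightarrow$(3), take $(f_k)$ from Lemma~\ref{l:lift}. By compactness of $K_G$, the differences $\int f_k\,d\mu-h_k(\mu)$ are bounded below by a positive constant. Now apply Proposition~\ref{p:round} with a sufficiently small section.

For (2)$\Rightarrow$(4), take $\varepsilon=1/(n+1)$ and let the $k$-th set be the union of the $k$-th levels of all columns. For (3)$\Rightarrow$(4), take $A=X$ and $h_k=1/(n+1)$.

Finally assume (4), and let $B$ be one of the $n$ sets. Then $0<\mu(B)\le2/(n+1)$ for all $\mu\in K_G$. The set $Y=X\setminus\bigcup_{g}gB$ is closed and invariant. It is null for every $\mu\in K_G$, since otherwise the normalized restriction of $\mu$ to $Y$ would be an element of $K_G$ vanishing on $B$. Let $(Y_j)$ be closed neighbourhoods of $Y$ decreasing to $Y$. The compact sets $\{\mu\in K_G:\mu(Y_j)\ge1/n\}$ decrease and have empty intersection, so one of them is empty. For that $j$, the union of $B$ and the interior of $Y_j$ is a section of measure at most $3/n$ for all $\mu\in K_G$.
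\end{proof}

In the language of \cite{Mel}, the following corollary says that each finite structure of the class $\mathcal K_Q$, for $Q=K_G$, is approximately realized in $X$.

\begin{cor}\label{c:partition}
Assume that the action has small sections. Let $h_1,\dots,h_n\in\Aff(K_G)$ be nonnegative with sum $1$, and let $0<\varepsilon<1$. There are pairwise disjoint open sets $B_k$ such that
\[
h_k(\mu)-\varepsilon<\mu(B_k)\le\mu(\overline{B_k})\le h_k(\mu)+\varepsilon
\]
for all $k$ and all $\mu\in K_G$.
\end{cor}

\begin{proof}
Apply (3) to $A=X$ and the functions $(1-\varepsilon)h_k$. The upper bound holds because $\overline{B_k}$ is disjoint from the other $B_j$.
\end{proof}

Here is how Melleray's theorem is recovered. Let $X$ be a Cantor space, let the action be minimal, and let $A$ be a nonempty clopen set. Suppose that $h\in\Aff(K_G)$ satisfies $0<h(\mu)\le\mu(A)$. Apply (3) to $h_1=(1-\varepsilon)h$ and $h_2(\mu)=\mu(A)-h(\mu)$. By compactness of $K_G$ we may shrink $B_1$ to a clopen set $B\subseteq A$ with $(1-\varepsilon)h(\mu)<\mu(B)<h(\mu)$. The choice $h(\mu)=\mu(A)/n$ gives approximate divisibility. The choice $h(\mu)=\mu(A')$, with $A'$ clopen, gives the Glasner--Weiss condition up to $\varepsilon$.

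The conditions of Theorem~\ref{t:equivalence} can fail for free actions. The example below rests on a standard Borsuk--Ulam computation (compare \cite{FH}). Tsukamoto, Tsutaya and Yoshinaga \cite{TTY} used an obstruction of this kind to produce a free action of $\Z$ without the marker property.

\begin{prop}\label{p:example}
Let $G=\bigoplus_{k\ge1}\Z/2$ act on the product of spheres $X=\prod_{k\ge1}S^{2^{k-1}}$, the $k$-th generator acting by the antipodal map of the $k$-th factor. This action is free, and there are no two disjoint open sets that both have positive measure for every $\mu\in K_G$.
\end{prop}

\begin{proof}
Freeness is clear. Since $G$ is amenable, every orbit closure carries an invariant measure, so two such open sets would be disjoint sections. Let $G_r$ be the subgroup generated by the first $r$ generators. By compactness, for some $r$ each of the two sections contains a closed set meeting every $G_r$-orbit. Hence some $\phi\in C(X,\R)$ is nonconstant on every $G_r$-orbit.

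Freeze the coordinates beyond the $r$-th. Projecting $(\phi(gx))_{g\in G_r}$ orthogonally to the constants gives a nowhere vanishing equivariant map from $\prod_{k\le r}S^{2^{k-1}}$ to the sum of all nontrivial real characters of $G_r$. The associated vector bundle over $\prod_{k\le r}\R P^{2^{k-1}}$ thus has vanishing top Stiefel--Whitney class. That class is
\[
\prod_{\emptyset\ne I\subseteq\{1,\dots,r\}}\ \sum_{k\in I}t_k\ \in\ \mathbb F_2[t_1,\dots,t_r]\big/\bigl(t_k^{2^{k-1}+1}: k\le r\bigr).
\]
For the lexicographic order with $t_r>\dots>t_1$, the leading monomial of this polynomial is $\prod_I t_{\max I}=\prod_kt_k^{2^{k-1}}$. This monomial survives in the quotient, so the class is nonzero, a contradiction.
\end{proof}

\section{Ranks in crossed products}\label{s:ranks}

Let $\mcA$ be a unital C$^*$-algebra which contains $C(X)$ as a unital subalgebra, together with unitaries implementing the elements of $G$. We recall what we need about the Cuntz semigroup $\Cu(\mcA)$; see \cite{CEI,ERS}. Its elements are classes of positive elements of $\mcA\otimes\mathcal K$, ordered by Cuntz subequivalence and added by direct sum. Every increasing sequence in $\Cu(\mcA)$ has a supremum. For a tracial state $\tau$, the formula $d_\tau(a)=\lim_k\tau(a^{1/k})$ defines an additive monotone map $\Cu(\mcA)\to[0,\infty]$ which preserves these suprema. The restriction of $\tau$ to $C(X)$ is given by a measure $\mu_\tau\in K_G$.

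For an open set $V$, let $[V]\in\Cu(\mcA)$ be the class of any nonnegative continuous function that is nonzero exactly on $V$. Let $\mathcal L$ be the set of bounded lower semicontinuous functions $X\to\N=\{0,1,\dots\}$. For $F\in\mathcal L$, put $[F]=\sum_{k\ge1}[\{F\ge k\}]$. The map $F\mapsto[F]$ is monotone, it satisfies $[F\circ g]=[F]$ for $g\in G$, and $d_\tau([F])=\int F\,d\mu_\tau$. The next fact is known, and we include its proof for convenience.

\begin{lemma}\label{l:additive}
We have $[F+F']=[F]+[F']$ for all $F,F'\in\mathcal L$.
\end{lemma}

\begin{proof}
We first check that $[V]+[W]=[V\cup W]+[V\cap W]$ for open $V$ and $W$. Take nonnegative continuous functions $a,b$ representing $[V]$ and $[W]$, and let
\[
y=\begin{pmatrix}a&b\\-ab^2&a^2b\end{pmatrix}\in M_2(C(X)).
\]
Then $yy^*=\operatorname{diag}\bigl(a^2+b^2,\ a^2b^2(a^2+b^2)\bigr)$ represents $[V\cup W]+[V\cap W]$. At each point of $X$, the matrices $y^*y$ and $\operatorname{diag}(a,b)$ have the same kernel. So these two elements are annihilated by the same pure states of $M_2(C(X))$, and they generate the same hereditary subalgebra. They are therefore Cuntz equivalent, as are $y^*y$ and $yy^*$.

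Repeatedly replacing a pair $V,W$ by $V\cup W,V\cap W$ sorts any finite list of open sets into a decreasing one. This changes neither the sum of their classes nor the sum of their indicator functions. The lemma follows.
\end{proof}

Rounding a real function up to an integer one costs little when its support has small measure. Lemma~\ref{l:key} lets us move a function onto such a support while respecting the order of $\Cu(\mcA)$.

\begin{lemma}\label{l:concentrate}
Assume that the action has small sections. Given a continuous $\psi\ge0$ and $\varepsilon>0$, there are $F'\in\mathcal L$ and a continuous $\psi'\ge F'$ such that:
\begin{enumerate}
\item $\int\psi\,d\mu\le\int F'\,d\mu\le\int\psi'\,d\mu\le\int\psi\,d\mu+\varepsilon$ for all $\mu\in K_G$;
\item $[F]\le[F']$ for every $F\in\mathcal L$ with $F\le\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:key} to a section $U$ with $(2\|\psi\|_\infty+1)\mu(U)\le\varepsilon$ on $K_G$. Put $\varphi_i^+=\min(1,2r\varphi_i)$ and $O_i=\{\varphi_i>1/(2r)\}$. The open sets $O_i$ cover $X$, and $\varphi_i^+=1$ on $O_i$. Moreover $\varphi_i\le\varphi_i^+\le\varphi_i+\mathbf 1_{\{0<\varphi_i<1\}}$. The continuous function
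\[
\rho=\sum_i(\psi\varphi_i^+)\circ g_i^{-1}
\]
therefore satisfies $\int\psi\,d\mu\le\int\rho\,d\mu\le\int\psi\,d\mu+2\|\psi\|_\infty\mu(U)$ for $\mu\in K_G$.

The closed support of $\rho$ lies in $U$. Choose a continuous $\chi$ with $0\le\chi\le\mathbf 1_U$ that equals $1$ on this support. Then $F'=\lceil\rho\rceil$ belongs to $\mathcal L$, it is bounded by $\psi'=\rho+\chi$, and (1) holds.

If $F\in\mathcal L$ and $F\le\psi$, then $\sum_i(F\mathbf 1_{O_i})\circ g_i^{-1}\le\rho\le F'$. By Lemma~\ref{l:additive},
\[
[F]\le\sum_i[F\mathbf 1_{O_i}]=\Bigl[\sum_i(F\mathbf 1_{O_i})\circ g_i^{-1}\Bigr]\le[F'].\qedhere
\]
\end{proof}

\begin{theorem}\label{t:ranks}
Assume that the action has small sections, and let $h\colon K_G\to(0,\infty]$ be lower semicontinuous and affine. There is $\xi\in\Cu(\mcA)$ with $d_\tau(\xi)=h(\mu_\tau)$ for every tracial state $\tau$ of $\mcA$.
\end{theorem}

\begin{proof}
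We begin with an observation. Every nonnegative $e\in\Aff(K_G)$ is a uniform limit of functions $\mu\mapsto\int f\,d\mu$ with $f\ge0$ continuous. Indeed, after scaling we may assume $e\le1$. Lemma~\ref{l:lift}, applied to $A=X$ and the pair $(1-\eta)e$, $(1-\eta)(1-e)$, then gives $f_1$ with $|\int f_1\,d\mu-e(\mu)|\le\eta$ on $K_G$.

The set $K_G$ is metrizable and $h$ has a positive lower bound. So $h$ is the pointwise supremum of a sequence $0<h_1<h_2<\cdots$ in $\Aff(K_G)$; see \cite[Chapter~I, \S1]{Alf}. We construct $F_k\in\mathcal L$ and continuous $\psi_k\ge F_k$, starting from $F_0=\psi_0=0$, so that for $k\ge1$
\[
[F_{k-1}]\le[F_k]\quad\text{and}\quad h_k(\mu)<\int F_k\,d\mu\le\int\psi_k\,d\mu<h_{k+1}(\mu)\quad(\mu\in K_G).
\]
Suppose that $F_{k-1}$ and $\psi_{k-1}$ are given, so that $\int\psi_{k-1}\,d\mu<h_k(\mu)$. By the observation there is a continuous $f\ge0$ with
\[
h_k(\mu)<\int(\psi_{k-1}+f)\,d\mu<h_{k+1}(\mu)\qquad(\mu\in K_G).
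\]
Apply Lemma~\ref{l:concentrate} to $\psi=\psi_{k-1}+f$, with $\varepsilon$ smaller than the minimum over $K_G$ of the gap in the second inequality. Since $F_{k-1}\le\psi$, the resulting $F'$ and $\psi'$ can serve as $F_k$ and $\psi_k$.

Let $\xi=\sup_k[F_k]$. Then $d_\tau(\xi)=\sup_k\int F_k\,d\mu_\tau=h(\mu_\tau)$.
\end{proof}

Now let $G$ be countably infinite and act freely and minimally, and let $\mcA=C(X)\rtimes_rG$. The space $X$ is then infinite, so Lemma~\ref{l:minimal} applies. By freeness, every tracial state factors through the canonical conditional expectation onto $C(X)$. Hence $\tau\mapsto\mu_\tau$ is an affine homeomorphism from the tracial states onto $K_G$, and Theorem~\ref{t:ranks} becomes the last theorem of the introduction.

We close with an operator-algebraic analogue of the fact, proved in \cite{Mel}, that divisibility is redundant in the presence of the Glasner--Weiss condition. Say that $\mcA$ has \emph{strict comparison by traces} if $\xi\le\zeta$ in $\Cu(\mcA)$ whenever $d_\tau(\xi)<d_\tau(\zeta)$ for all tracial states $\tau$.

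\begin{cor}
Let a countably infinite group $G$ act freely and minimally on $X$, preserving some probability measure, and suppose that $\mcA=C(X)\rtimes_rG$ has strict comparison by traces. If $\xi$ is the class of a positive element of a matrix algebra over $\mcA$ and $n\ge1$, then there is $\zeta\in\Cu(\mcA)$ with $n\zeta\le\xi\le(n+1)\zeta$.
\end{cor}

\begin{proof}
We may assume that $\xi\ne0$. Invariant measures have full support and the conditional expectation is faithful, so all tracial states are faithful. Thus $\tau\mapsto d_\tau(\xi)$ is bounded, strictly positive, lower semicontinuous and affine. Theorem~\ref{t:ranks} provides $\zeta$ with $d_\tau(\zeta)=d_\tau(\xi)/(n+\frac12)$ for all $\tau$. Both inequalities follow from strict comparison.
\end{proof}

\begin{thebibliography}{TTY}

\bibitem[Alf]{Alf} E.~M. Alfsen, \emph{Compact convex sets and boundary integrals}, Springer, 1971.

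\bibitem[BP]{BP} P. Boldrini and A. Prasad, \emph{Topologically free minimal actions without dynamical comparison}, arXiv:2607.01896.

\bibitem[CEI]{CEI} K.~T. Coward, G.~A. Elliott and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for C$^*$-algebras}, J. Reine Angew. Math. \textbf{623} (2008), 161--193.

\bibitem[DT]{DT} M. Dadarlat and A.~S. Toms, \emph{Ranks of operators in simple C$^*$-algebras}, J. Funct. Anal. \textbf{259} (2010), 1209--1229.

\bibitem[DS]{DS} L.~E. Dubins and E.~H. Spanier, \emph{How to cut a cake fairly}, Amer. Math. Monthly \textbf{68} (1961), 1--17.

\bibitem[ERS]{ERS} G.~A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a C$^*$-algebra}, Amer. J. Math. \textbf{133} (2011), 969--1005.

\bibitem[FH]{FH} E. Fadell and S. Husseini, \emph{An ideal-valued cohomological index theory with applications to Borsuk--Ulam and Bourgin--Yang theorems}, Ergodic Theory Dynam. Systems \textbf{8$^*$} (1988), 73--85.

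\bibitem[Fan]{Fan} K. Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. \textbf{39} (1953), 42--47.

\bibitem[GPS]{GPS} T. Giordano, I.~F. Putnam and C.~F. Skau, \emph{Topological orbit equivalence and C$^*$-crossed products}, J. Reine Angew. Math. \textbf{469} (1995), 51--111.

\bibitem[GL]{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem[GW]{GW} E. Glasner and B. Weiss, \emph{Weak orbit equivalence of Cantor minimal systems}, Internat. J. Math. \textbf{6} (1995), 559--579.

\bibitem[IM]{IM} T. Ibarluc\'ia and J. Melleray, \emph{Dynamical simplices and minimal homeomorphisms}, Proc. Amer. Math. Soc. \textbf{145} (2017), 4981--4994.

\bibitem[KS]{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. \textbf{374} (2020), 1--31.

\bibitem[Lin]{Lin} E. Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{89} (1999), 227--262.

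\bibitem[LW]{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. \textbf{115} (2000), 1--24.

\bibitem[Mel]{Mel} J. Melleray, \emph{Dynamical simplices and Fra\"iss\'e theory}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 3111--3126.

\bibitem[Nar]{Nar} P. Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift embeddability}, arXiv:2410.01757.

\bibitem[Niu]{Niu} Z. Niu, \emph{Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous C$^*$-algebras}, J. Anal. Math. \textbf{146} (2022), 595--672.

\bibitem[Thi]{Thi} H. Thiel, \emph{Ranks of operators in simple C$^*$-algebras with stable rank one}, Comm. Math. Phys. \textbf{377} (2020), 37--76.

\bibitem[TTY]{TTY} M. Tsukamoto, M. Tsutaya and M. Yoshinaga, \emph{$G$-index, topological dynamics and the marker property}, Israel J. Math. \textbf{251} (2022), 737--764.

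\end{thebibliography}
\end{document}
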